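\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amssymb,mathtools,esint,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\pO}{\partial\Omega}
\newcommand{\ds}{\,d\sigma}
\newcommand{\dy}{\,dy}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\title[Neumann and regularity problems for the $p$-Laplacian]{Neumann and regularity problems for the $p$-Laplacian in Lipschitz domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{$p$-Laplacian; Lipschitz domain; Nontangential maximal function; Measure data}

\begin{document}

\begin{abstract}
We solve the Neumann and regularity problems for the $p$-Laplace equation, $1<p<\infty$, in Lipschitz domains, with $L^q$ estimates for the nontangential maximal function of the gradient.
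This extends the theorems of Jerison--Kenig, Verchota and Dahlberg--Kenig to $p\ne2$, in the optimal range of exponents for the Neumann problem.
The main tool is a pointwise gradient estimate, obtained by treating the boundary flux as a measure datum.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the boundary value problems
\begin{equation}\label{problems}
(\mathrm N)\ \left\{\begin{aligned}\dv A(Du)&=0&&\text{in }\Omega,\\ A(Du)\cdot\nu&=g&&\text{on }\pO,\end{aligned}\right.
\qquad\qquad
(\mathrm R)\ \left\{\begin{aligned}\dv A(Du)&=0&&\text{in }\Omega,\\ u&=f&&\text{on }\pO,\end{aligned}\right.
\end{equation}
where
\[ A(z)\coloneqq|z|^{p-2}z,\qquad 1<p<\infty. \]
The set $\Omega\subset\R^n$, $n\ge2$, is always a bounded Lipschitz domain with connected boundary, and no smallness is required of its Lipschitz constant. We write $\nu$ for the outer normal, $\sigma$ for the surface measure and $D_T$ for the tangential gradient. In the Neumann problem $(\mathrm N)$ the datum lies in a Lebesgue space on $\pO$, and in the regularity problem $(\mathrm R)$ it lies in $W^{1,q}(\pO)$. The question is whether these norms control the nontangential maximal function
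\[ N(Du)(x)\coloneqq\sup_{\Gamma(x)}|Du|,\qquad \Gamma(x)\coloneqq\{y\in\Omega:|y-x|<a\dist(y,\pO)\},\quad x\in\pO. \]
The aperture $a\ge2$ is fixed, and large in terms of the Lipschitz constant of $\Omega$.

\subsection{Nontangential estimates and potential estimates}
For $p=2$ the answer is classical. Fabes, Jodeit and Rivi\`ere \cite{FJR} proved the estimates
\begin{equation}\label{linear}
\|N(Du)\|_{L^q(\pO)}\le c\|g\|_{L^q(\pO)},\qquad \|N(Du)\|_{L^q(\pO)}\le c\|D_Tf\|_{L^q(\pO)}
\end{equation}
in $C^1$ domains for $1<q<\infty$. In Lipschitz domains, Jerison and Kenig \cite{JK81} obtained them for $q=2$ from the Rellich identity. The optimal range $1<q<2+\varepsilon$ is due to Verchota \cite{Ve} for $(\mathrm R)$ and to Dahlberg and Kenig \cite{DK} for $(\mathrm N)$. For convex domains see \cite{GS}. These proofs rely on linear tools, such as layer potentials, harmonic measure and atomic decompositions. Duality with the $L^q$ Dirichlet problem is not available for $p\neq 2$ either: by an example of Wolff \cite{Wo}, bounded $p$-harmonic functions need not have boundary limits almost everywhere.

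For $p\ne2$, the closest results we know of concern \emph{positive solutions that vanish on a portion of the boundary}. For these, Lewis and Nystr\"om \cite{LN} showed that $Du$ has nontangential limits and that $N(Du)\in L^{p+\varepsilon}$ locally on that portion; see \cite{AN} for rougher domains. Problems with homogeneous boundary conditions were studied by Savar\'e \cite{Sa}, who proved fractional differentiability in Lipschitz domains, and in \cite{BL,CM}, where gradient bounds in convex domains are established. The Dirichlet-to-Neumann map of the $p$-Laplacian was investigated in \cite{Ha}. To the best of our knowledge, no analog of \eqref{linear} for general boundary data was known in Lipschitz domains, for any $p\ne2$ and any $q$.

Our approach comes from the interior theory of the equation $-\dv A(Du)=\mu$, in which $|A(Du)|$ is bounded pointwise by the Riesz potential
\[ \mathbf I_1^\mu(x,R)=\int_0^R\frac{|\mu|(B_r(x))}{r^{n-1}}\frac{dr}r \]
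plus an average of the gradient. This was proved in \cite{DM,KM13} for $p>2-1/n$. For smaller $p$, the natural integrability exponents drop below one; see \cite{DZ,NP}. Byun, Song and Youn \cite{BSY} treated that range in the presence of an irregular obstacle. They use an excess functional with a small exponent, together with reverse H\"older inequalities coming from bounded test functions, to obtain an excess decay estimate in which the measure enters only through $r^{1-n}|\mu|(B_r)$.

We apply this idea to $\mu=g\,\sigma$, with the trace $f$ as a second irregular datum. The potential $\mathbf I_1^\mu$ is then infinite at almost every boundary point where $g\ne0$. However, a solution with vanishing Cauchy data extends by a constant across $\pO$, so its gradient vanishes on $\pO$. As a result, the sum over scales in $\mathbf I^\mu_1$ can be replaced by a supremum.

\subsection{Main results}
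A function is $p$-harmonic if it is a continuous $W^{1,p}_\loc$ solution of $\dv A(Du)=0$. If $u$ is $p$-harmonic in $\Omega$ and $N(Du)$ is finite a.e., then $u$ and $Du$ have nontangential limits a.e. (Lemma~\ref{fatou}). The boundary conditions in \eqref{problems} refer to these limits.

\subsubsection{Solvability}
In the next two theorems, $q_\Omega\in(p,\infty]$ is an exponent that depends only on $n$, $p$ and $\Omega$. Its existence is part of the statements.

\begin{theorem}\label{thm.N}
Let $p-1<q<q_\Omega$ and let $g\in L^{q/(p-1)}(\pO)$ have mean zero. Then $(\mathrm N)$ has a solution with $N(Du)\in L^q(\pO)$. It is unique up to an additive constant, and
\begin{equation}\label{est.N}
\|N(A(Du))\|_{L^{q/(p-1)}(\pO)}\le c\|g\|_{L^{q/(p-1)}(\pO)}
\end{equation}
with $c\equiv c(n,p,q,\Omega)$. Moreover, for every finite signed measure $\mu$ on $\pO$ with $\mu(\pO)=0$, there is a $p$-harmonic function $u$ such that $\int_\Omega A(Du)\cdot D\varphi\dy=\int\varphi\,d\mu$ for all Lipschitz $\varphi$, and
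\begin{equation}\label{est.weak}
\sup_{t>0}\,t\,\sigma(\{N(A(Du))>t\})\le c(n,p,\Omega)\,|\mu|(\pO).
\end{equation}
\end{theorem}

\begin{theorem}\label{thm.R}
Let $q_*\coloneqq\max\{1,\min\{p,n\}-1\}$, $q_*<q<q_\Omega$ and $f\in W^{1,q}(\pO)$. Then $(\mathrm R)$ has a unique solution with $N(Du)\in L^q(\pO)$, and
\begin{equation}\label{est.R}
\|N(Du)\|_{L^q(\pO)}\le c\|D_Tf\|_{L^q(\pO)}
\end{equation}
with $c\equiv c(n,p,q,\Omega)$.
\end{theorem}

\begin{theorem}\label{thm.C1}
If $\Omega$ is of class $C^1$ or convex, then one can take $q_\Omega=\infty$.
\end{theorem}

\begin{remark}\label{rmk.sharp}
For $p=2$, both ranges reduce to $1<q<2+\varepsilon$. We show in Section~\ref{sec.sharp} that:
\begin{itemize}
\item[(i)] for every $q>p$, each of the two theorems fails in some Lipschitz domain;
\item[(ii)] estimate \eqref{est.N} fails for $q=p-1$;
\item[(iii)] if $2<p\le n-1$ and $1<q<p-1$, then \eqref{est.R} fails in some Lipschitz domain.
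\end{itemize}
When $p\le2$ or $n=2$ we have $q_*=1$. In the remaining case $n\ge3$, $p>n-1$, we do not know whether $q_*$ can be lowered. We also leave open the validity of \eqref{est.R} at $q=q_*>1$.
\end{remark}

\subsubsection{A pointwise estimate}
All a priori estimates are proved in the following class.

\begin{definition}
A $p$-harmonic function $u\in W^{1,p}(\Omega)$ has \emph{flux} $g\in L^{p'}(\pO)$ if
\begin{equation}\label{flux}
\int_\Omega A(Du)\cdot D\varphi\dy=\int_{\pO}g\varphi\ds\qquad\text{for all }\varphi\in W^{1,p}(\Omega).
\end{equation}
It is a \emph{regular solution} if it has such a flux and its trace $f$ belongs to $W^{1,p}(\pO)$.
\end{definition}

By Lemma~\ref{rellich}, each of the two requirements implies the other. Let $M$ denote the Hardy--Littlewood maximal operator on $\pO$.

\begin{theorem}\label{thm.pt}
Let $u$ be a regular solution with trace $f$ and flux $g$. Then
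\begin{equation}\label{est.pt}
N(Du)(x)\le c\,M(D_Tf)(x)+c\,[Mg(x)]^{\frac1{p-1}}
\end{equation}
at every $x\in\pO$, where $c\equiv c(n,p,\Omega)$.
\end{theorem}

Combined with a Rellich inequality, this gives the case $q=p$. To go below $p$, we compare $u$ with solutions that have bounded data and agree with $u$ on most of the boundary. For $(\mathrm N)$ they are produced by a boundary version of the $L^1$ penalization that De Filippis, Kuusi and Mingione \cite{DKM} used for interior second order estimates. For $(\mathrm R)$ they come from Lipschitz truncation \cite{AF,Le93}, which we apply at all dyadic levels and sum by means of a Kato type inequality.

Section~\ref{sec.pre} fixes the notation, and Section~\ref{sec.reg} contains the Rellich inequality and a Fatou theorem for gradients. Theorem~\ref{thm.pt} is proved in Section~\ref{sec.decay}. Sections~\ref{sec.below} and \ref{sec.above} give the a priori estimates for $q<p$ and $q>p$, respectively. The proofs of Theorems~\ref{thm.N}--\ref{thm.C1} are completed in Section~\ref{sec.proof}.

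\section{Preliminaries}\label{sec.pre}

\subsection{Notation}
The letter $c$ stands for constants, at least one, that may change at each occurrence. Unless otherwise indicated, they depend only on $n$, $p$, $\Omega$, the aperture and the exponents under discussion. We set
\[ p'\coloneqq\frac p{p-1},\qquad \chi\coloneqq\frac n{n-1},\qquad d(y)\coloneqq\dist(y,\pO),\qquad T_k(t)\coloneqq\max\{-k,\min\{t,k\}\}, \]
and write $\|\cdot\|_q$ for the (quasi)norm of $L^q(\pO)$.

There are $m\ge1$ and $R_0>0$ with the following property. Each $x\in\pO$ is the origin of orthonormal coordinates $(y',y_n)$ in which $\Omega\cap Z_{8R_0}=D_{8R_0}$, where
\[ Z_r\coloneqq\{|y'|<r,\ |y_n-h(y')|<r\},\quad D_r\coloneqq Z_r\cap\{y_n>h(y')\},\quad \Delta_r\coloneqq Z_r\cap\{y_n=h(y')\}, \]
and $h$ is an $m$-Lipschitz function with $h(0)=0$. We fix one such chart for each $x$. The \emph{flattening map} $(y',t)\mapsto(y',h(y')+t)$ is bi-Lipschitz and preserves volume. Hence the Sobolev, Poincar\'e and trace inequalities hold in $D_r$ with constants that depend on $h$ only through $m$. In $D_{4R_0}$, $d(y)$ is comparable to $y_n-h(y')$. Functions on $\Delta_r$ are identified with functions of $y'$.

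\subsection{Basic properties of solutions and maximal functions}
Standard facts about $p$-harmonic functions, such as the comparison principle and Harnack's inequality, can be found in \cite{HKM}. By local boundedness and \cite{DiB,To}, there is $\alpha\equiv\alpha(n,p)\in(0,1)$ such that, if $u$ is $p$-harmonic in $B_r$, then for all $s>0$ and $b\in\R$
\begin{equation}\label{interior}
\sup_{B_{r/2}}\big(|u-b|+r|Du|\big)+r^{1+\alpha}[Du]_{C^{\alpha}(B_{r/2})}\le c(n,p,s)\Big(\fint_{B_r}|u-b|^s\dy\Big)^{1/s}.
\end{equation}
In particular, a Lipschitz $p$-harmonic function on $\R^n$ is affine.

We take $Mg(x)$ to be the supremum of $\fint_S|g|\ds$ over all surface balls $S=\pO\cap B_r(z)$, $z\in\pO$, that contain $x$. Thus $\|g\|_1\le cMg(x)$. The operator $M$ is bounded on $L^s(\pO)$ for $s>1$, and
\begin{equation}\label{maximal}
\sigma(\{Mg>t\})\le\frac ct\int_{\{|g|>t/2\}}|g|\ds,\qquad M\big((Mg)^\vartheta\big)\le c\,(Mg)^\vartheta\quad(0<\vartheta<1).
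\end{equation}
The second inequality is due to Coifman and Rochberg \cite{CR}. The next lemma is also well known.

\begin{lemma}\label{embed}
Let $w$ be continuous in $\Omega$ and let $s>0$. Then $|w(y)|\le c\,d(y)^{-(n-1)/s}\|N(w)\|_s$ in $\Omega$, $\|w\|_{L^{\chi s}(\Omega)}\le c\|N(w)\|_s$, and
\[ r^{-n}\int_{\Omega\cap B_r(x)}|w|^{\chi s}\dy\le c\,[M(N(w)^s)(x)]^\chi\qquad\text{for }x\in\pO,\ r>0. \]
\end{lemma}

\begin{proof}
A point $y$ lies in $\Gamma(z)$ for all $z$ in a surface ball of radius $d(y)$, centered at a boundary point nearest to $y$. This gives the first bound. Let $r\le R_0$ and $I=\int_{\pO\cap B_{cr}(x)}N(w)^s\ds$. For $z\in\Delta_r$ and $0<t<r$ we get $|w(z+te_n)|^s\le\min\{N(w)(z)^s,cIt^{1-n}\}$. Raising this to the power $\chi$ and integrating in $t$, and then in $z$, gives $\int_{D_r}|w|^{\chi s}\dy\le cI^\chi$. The other two assertions follow.
\end{proof}

\subsection{A modified excess functional}
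Fix $\tau\equiv\tau(n,p)\in(0,p-1)$ so small that
\begin{equation}\label{exponents}
\kappa\coloneqq(1+\tau)(p-1)<\chi\gamma_0,\qquad\text{where }\gamma_0\coloneqq p-1-\tau.
\end{equation}
The exponent $\kappa$ may be less than one. As in \cite[Section~2.3]{BSY}, we therefore minimize over constants instead of subtracting averages. We apply the functional to $u$ itself:
\[ E(u;x,r)\coloneqq\frac1r\min_{b\in\R}\Big(\fint_{D_r}|u-b|^\kappa\dy\Big)^{1/\kappa},\qquad
E^*(u;x)\coloneqq\sup_{0<r\le R_0}E(u;x,r)+\min_{b\in\R}\|u-b\|_{L^\kappa(\Omega)}. \]
If $u$ is $p$-harmonic in $\Omega$, then \eqref{interior} in the balls $B_{d(y)}(y)$, $y\in\Gamma(x)$, shows that
\begin{equation}\label{N.E}
N(Du)(x)\le cE^*(u;x).
\end{equation}

\section{Regularity at the boundary}\label{sec.reg}

The Rellich identity requires boundary values of $Du$, which are not yet at our disposal. We therefore begin with the translation method of Savar\'e \cite{Sa}. Put $L_{r,t}\coloneqq\{|y'|<r,\ 0<y_n-h(y')<t\}$.

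\begin{lemma}\label{rellich}
Let $u\in W^{1,p}(\Omega)$ be $p$-harmonic, with trace $f$. Assume either that $u$ has a flux $g\in L^{p'}(\pO)$, and put $H=|g|^{1/(p-1)}$, or that $f\in W^{1,p}(\pO)$, and put $H=|D_Tf|$. Then $u$ is regular. In every chart, for $r\le2R_0$ and $0<t\le r/c$,
\begin{equation}\label{rellich.loc}
\frac1t\int_{L_{r,t}}|Du|^p\dy+\int_{\Delta_r}\big(|D_Tf|^p+|g|^{p'}\big)\ds\le c\int_{\Delta_{2r}}H^p\ds+\frac cr\int_{D_{2r}}|Du|^p\dy
\end{equation}
with $c\equiv c(n,p,m)$. Moreover,
\begin{equation}\label{rellich.glob}
\|D_Tf\|_p^p+\|g\|_{p'}^{p'}\le c\|H\|_p^p.
\end{equation}
\end{lemma}

\begin{proof}
Let $Q=\int_{\Delta_{2r}}H^p\ds+r^{-1}\int_{D_{2r}}|Du|^p\dy$. Take a Lipschitz function $0\le\eta\le1$, compactly supported in $Z_{2r}$, with $\eta=1$ on $Z_r$ and $|D\eta|\le c/r$. For $t\le r/c$, the maps $\Psi_{\pm}(y)=y\pm t\eta(y)e_n$ are bi-Lipschitz, equal the identity outside $Z_{2r}$, and satisfy $|D\Psi_\pm-\mathrm{Id}|\le ct/r$.

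In the first case, $u$ minimizes $\frac1p\int_\Omega|Dv|^p\dy-\int_{\pO}gv\ds$. We compare it with $v=u\circ\Psi_+$. The set $L=\Omega\setminus\Psi_+(\Omega)$ contains $L_{r,t}$, and a change of variables gives
\[ \int_\Omega|Dv|^p\dy\le\int_\Omega|Du|^p\dy-\int_L|Du|^p\dy+ctQ. \]
On $\pO$, the difference $v-u$ is the integral of $D_nu$ over a vertical segment in $L$ of length at most $t$. By minimality and H\"older's inequality,
\[ \int_L|Du|^p\dy\le ctQ+c(tQ)^{1/p'}\Big(\int_L|Du|^p\dy\Big)^{1/p}. \]
Hence
\begin{equation}\label{layer}
\int_{L_{r,t}}|Du|^p\dy\le ctQ.
\end{equation}

In the second case, extend $u$ to $Z_{2r}\setminus\Omega$ by $f(y')$, and let $v=u\circ\Psi_-$. Then $v-u\in W_0^{1,p}(\Omega)$ and $\int_\Omega|Dv|^p\dy\le\int_\Omega|Du|^p\dy+ctQ$. Using the equation, we get
\[ \int_\Omega\Big[\frac1p|Dv|^p-\frac1p|Du|^p-A(Du)\cdot(Dv-Du)\Big]\dy\le ctQ. \]
The integrand is nonnegative, and by Young's inequality it is at least $\frac1{2p'}|Du|^p-c|Dv|^p$. Since $v(y)=f(y')$ in $L_{r,t}$, we obtain \eqref{layer} again.

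In both cases, the functions $\fint_0^tu(y',h(y')+s)\,ds$ converge to $f$ in $L^p$ as $t\to0$. Thus \eqref{layer} yields $f\in W^{1,p}(\Delta_r)$ and $\int_{\Delta_r}|D_Tf|^p\ds\le cQ$. Next, let $\varphi\in C_c^\infty(Z_r)$ and $\zeta_t=(1-(y_n-h(y'))/t)_+$. The equation allows us to replace $\varphi$ by $\varphi\zeta_t$ in the first integral below, so
\begin{equation}\label{flux.layer}
\Big|\int_\Omega A(Du)\cdot D\varphi\dy\Big|\le\liminf_{t\to0}\frac ct\int_{L_{r,t}}|Du|^{p-1}|\varphi|\dy\le cQ^{1/p'}\|\varphi\|_{L^p(\Delta_r)}.
\end{equation}
By a partition of unity and density, $u$ has a flux, and \eqref{rellich.loc} holds. Finally, \eqref{rellich.glob} follows by covering $\pO$ and using the energy estimate $\int_\Omega|Du|^p\dy\le c\|H\|_p^p$.
\end{proof}

\begin{lemma}\label{fatou}
Let $u$ be $p$-harmonic in $\Omega$. Then $u$ and $Du$ have nontangential limits at almost every point where $N(Du)<\infty$. Almost everywhere on this set, the tangential part of the limit of $Du$ is the approximate tangential gradient of the limit of $u$.
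\end{lemma}

\begin{proof}
Fix a chart and $\lambda>0$. Let $K=\overline{\Delta_{R_0}}\cap\{N(Du)\le\lambda\}$, assumed nonempty, let $K'$ be its projection to $\R^{n-1}$, and put $h_K=h+\dist(\cdot,K')$. Every point of $Z_{2R_0}$ above the graph of $h_K$ lies in $\Gamma(x)$ for some $x\in K$. Hence, near $K$, the function $u$ is Lipschitz up to this graph. As in \eqref{flux.layer}, it has a bounded flux there.

For almost every $x\in K$ the following hold: $h$ and $h_K$ are differentiable at $x'$ with the same gradient; $y'\mapsto u(y',h_K(y'))$ is differentiable at $x'$; and $x'$ is a Lebesgue point of the density of the flux with respect to $dy'$. Fix such an $x$ and write $\nu=\nu(x)$.

As $r\to0$, the functions $(u(x+ry)-u(x))/r$ subconverge in $C^1_\loc(\{y\cdot\nu<0\})$. Any limit $w$ is Lipschitz and $p$-harmonic in this half-space. On its boundary, $w$ has a linear trace $\xi_T\cdot y$, with $\xi_T\perp\nu$, and a constant flux $g_0$. Neither $\xi_T$ nor $g_0$ depends on the subsequence. By strict monotonicity, there is a unique $\xi\in\xi_T+\R\nu$ with $A(\xi)\cdot\nu=g_0$. Extend $w$ by $\xi\cdot y$ to the other half-space. Since traces and fluxes match, the extension is Lipschitz and $p$-harmonic in $\R^n$, and therefore equals $\xi\cdot y$. The limit is thus unique, which means that $Du\to\xi$ nontangentially at $x$.
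\end{proof}

We will also use the Gauss--Green formula in the following form. If $X$ is continuous and divergence free in $\Omega$, has nontangential limits a.e., and $N(X)\in L^1(\pO)$, then
\begin{equation}\label{gauss}
\int_\Omega X\cdot D\varphi\dy=\int_{\pO}\varphi\,X\cdot\nu\ds\qquad\text{for all Lipschitz }\varphi.
\end{equation}
To see this, localize $\varphi$ to a chart, integrate by parts in $\{y_n>h(y')+t\}$, and let $t\to0$. The proofs of Lemma~\ref{fatou} and of \eqref{gauss} are local, so both apply to functions defined only in $D_r$.

\section{Excess decay and proof of Theorem~\ref{thm.pt}}\label{sec.decay}

\subsection{Estimates with an integrable flux}
The first lemma is a boundary version of \cite[Lemmas~4.1 and 4.2]{BSY}, which in turn build on \cite{KM18,NP}. It is stated for a rescaled chart.

\begin{lemma}\label{caccio}
Let $u\in W^{1,p}(D_1)$ and $g\in L^{p'}(\Delta_1)$ satisfy \eqref{flux} in $D_1$, for test functions that vanish outside a compact subset of $Z_1$. Assume that $\fint_{D_1}|u|^\kappa\dy\le1$ and $\int_{\Delta_1}|g|\ds\le1$. Then, with $U\coloneqq1+|u|$ and some $\kappa_1\equiv\kappa_1(n,p)>p-1$,
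\[ \|U^{\gamma_0/p}\|_{W^{1,p}(D_{1/2})}+\int_{D_{1/2}}\big(U^{\chi\gamma_0}+|Du|^{\kappa_1}\big)\dy\le c(n,p,m). \]
\end{lemma}

\begin{proof}
Let $\eta$ be a cutoff function in $Z_1$, equal to one on $Z_{1/2}$. The test function $\sgn(u)(1-U^{-\tau})\eta^p$ is bounded by one, so
\[ \tau\int_{D_1}U^{-1-\tau}|Du|^p\eta^p\dy\le p\int_{D_1}|Du|^{p-1}\eta^{p-1}|D\eta|\dy+1. \]
By Young's inequality, the left-hand side is at most $c\int_{D_1}U^\kappa|D\eta|^p\dy+c\le c$. This bounds $U^{\gamma_0/p}$ in $W^{1,p}(D_{1/2})$, and hence in $L^{\chi p}(D_{1/2})$. Define $\kappa_1\in(0,p)$ by $(1+\tau)\kappa_1/(p-\kappa_1)=\chi\gamma_0$. Then $\kappa_1>p-1$ by \eqref{exponents}, and $|Du|^{\kappa_1}\le U^{-1-\tau}|Du|^p+U^{\chi\gamma_0}$.
\end{proof}

\subsection{Decay of the excess}
In the next lemma the trace is controlled only in measure. This is what will allow exponents $q<1$ in Theorem~\ref{thm.N}.

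\begin{lemma}\label{decay}
There are $\theta,\delta\in(0,1/2)$, depending only on $n,p,m$, with the following property. Let $u$ be a regular solution, $x\in\pO$, $r\le R_0$ and $\lambda>0$. Suppose that, for some $b\in\R$,
\begin{equation}\label{decay.hyp}
\int_{\Delta_r}|g|\ds\le\delta\lambda^{p-1}r^{n-1},\qquad\sigma\big(\Delta_r\cap\{|f-b|>\delta\lambda r\}\big)\le\delta r^{n-1}.
\end{equation}
If $E(u;x,r)\le\lambda$, then $E(u;x,\theta r)\le\lambda/2$.
\end{lemma}

\begin{proof}
The number $\theta$ is fixed in Step~3. Suppose that no $\delta$ works. After scaling and subtracting constants, we have counterexamples $u_k$, $g_k$, $b_k$, $h_k$ with $r=\lambda=1$ and $\delta=1/k$, to which Lemma~\ref{caccio} applies. We pass to subsequences without comment.

\emph{Step 1: The limit function.} The $h_k$ converge uniformly to an $m$-Lipschitz function $h$, to which $Z_r$ and $D_r$ now refer. By \eqref{interior}, $u_k\to u$ in $C^1_\loc(D_1)$. After flattening, all the functions are defined on one cylinder. Since $\kappa<\chi\gamma_0$ and $p-1<\kappa_1$, Lemma~\ref{caccio} and Vitali's theorem give
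\begin{equation}\label{conv}
u_k\to u\quad\text{in }L^\kappa(D_{1/2}),\qquad A(Du_k)\to A(Du)\quad\text{in }L^1(D_{1/2}).
\end{equation}
The traces of $(1+|u_k|)^{\gamma_0/p}$ are bounded in $L^p(\Delta_{1/2})$. Together with \eqref{decay.hyp}, this shows that $|b_k|\le c(n,p,m)$ for large $k$, so $b_k\to b$. For each $j$, the flattened truncations $T_j(u_k)$ are bounded in $W^{1,p}$, and their traces converge in measure to $T_j(b)$. Thus $T_j(u)$ has trace $T_j(b)$ on $\Delta_{1/2}$.

Extend $u$ by $b$, and $Du$ by zero, to the rest of $Z_{1/2}$, and put $U=1+|u|$. Then $T_j(u)$ and $U^{\gamma_0/p}$ belong to $W^{1,p}(Z_{1/2})$. Since $g_k\to0$ in $L^1$, we have $\dv A(Du)=0$ in $Z_{1/2}$ in the sense of distributions.

\emph{Step 2: The limit has finite energy.} Let $\beta>0$ and $0\le\eta\in C^\infty_c(Z_{1/2})$. Test the equation for $u_k$ with $\eta\,T_j\big(\sgn(u_k)((1+|u_k|)^\beta-1)\big)$. Let $k\to\infty$, using Fatou's lemma and \eqref{conv}, and then let $j\to\infty$. We find
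\begin{equation}\label{boot}
\beta\int U^{\beta-1}|Du|^p\eta\dy\le\int U^\beta|Du|^{p-1}|D\eta|\dy.
\end{equation}
Assume that $U^{\gamma/p}\in W^{1,p}_\loc(Z_{1/2})$ for some $\gamma\ge\gamma_0$. Put $\tilde\gamma=\gamma(\chi+p-1)/p$ and $\beta=\tilde\gamma-p+1$. By \eqref{exponents}, $\beta>0$. Since $\beta p+(p-\gamma)(p-1)=\chi\gamma$, the inequalities of Young and Sobolev give
\[ U^\beta|Du|^{p-1}\le U^{\gamma-p}|Du|^p+U^{\chi\gamma}\in L^1_\loc(Z_{1/2}). \]
Then \eqref{boot} shows that $U^{\tilde\gamma/p}\in W^{1,p}_\loc(Z_{1/2})$. The ratio $\tilde\gamma/\gamma$ is a fixed number greater than one, so we reach $\gamma\ge p$ after finitely many steps. Hence $u\in W^{1,p}_\loc(Z_{1/2})$, and $u$ is $p$-harmonic in $Z_{1/2}$.

\emph{Step 3: Conclusion.} We have $\|u-b\|_{L^\kappa(Z_{1/2})}\le c(n,p,m)$, so \eqref{interior} applies in a ball of radius $1/c(m)$ about the origin. As $u=b$ below the graph, $u(0)=b$ and $Du(0)=0$. Therefore $|u-b|\le c_0\theta^{1+\alpha}$ in $D_\theta$ for all $\theta\le1/c_0$, where $c_0\equiv c_0(n,p,m)$. Fix such a $\theta$ with $c_0\theta^\alpha\le1/4$. By \eqref{conv}, $\limsup_kE(u_k;0,\theta)\le1/4$, which is a contradiction.
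\end{proof}

\subsection{The pointwise estimate}
In view of \eqref{N.E}, Theorem~\ref{thm.pt} is the case $\tilde f=f$ of the following result.

\begin{lemma}\label{pointwise}
There is $\delta_1\equiv\delta_1(n,p,\Omega)>0$ with the following property. Let $u$ be a regular solution, let $\tilde f\in W^{1,p}(\pO)$, and put $\Sigma=\{f\ne\tilde f\}$. If $M(\mathbf 1_\Sigma)(x)\le\delta_1$, then
\[ E^*(u;x)\le c\,M(D_T\tilde f)(x)+c\,[Mg(x)]^{\frac1{p-1}}. \]
\end{lemma}

\begin{proof}
We begin with the truncation argument of \cite{BG}. Let $b_0$ be a median of $u$ in $\Omega$. Testing \eqref{flux} with $T_k(u-b_0)$ and using the Sobolev--Poincar\'e inequality, we get
\[ k^p\,|\{|u-b_0|\ge k\}|^{1/\chi}\le c\int_\Omega|DT_k(u-b_0)|^p\dy\le ck\|g\|_1\qquad\text{for all }k>0. \]
Since $\kappa<\chi(p-1)$, it follows that
\begin{equation}\label{top}
E(u;x,R_0)+\|u-b_0\|_{L^\kappa(\Omega)}\le c\|g\|_1^{\frac1{p-1}}\le c\,[Mg(x)]^{\frac1{p-1}}.
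\end{equation}
Let $\lambda=c_1\big(M(D_T\tilde f)(x)+[Mg(x)]^{1/(p-1)}\big)$, which we may assume to be positive and finite. For $r\le R_0$, let $b$ be the average of $\tilde f$ over $\Delta_r$. By the inequalities of Chebyshev and Poincar\'e,
\[ \sigma\big(\Delta_r\cap\{|f-b|>\delta\lambda r\}\big)\le\sigma(\Delta_r\cap\Sigma)+\frac c{\delta\lambda}\int_{\Delta_r}|D_T\tilde f|\ds\le c\Big(\delta_1+\frac1{\delta c_1}\Big)r^{n-1}. \]
If $\delta_1$ is small and $c_1$ is large, then \eqref{decay.hyp} holds for every $r\le R_0$, and $E(u;x,R_0)\le\lambda$ by \eqref{top}. Lemma~\ref{decay} and induction give $E(u;x,\theta^jR_0)\le\lambda$ for all $j\ge0$. Hence $E(u;x,r)\le c\lambda$ for all $r\le R_0$, and the claim follows from \eqref{top}.
\end{proof}

By \eqref{est.pt} and \eqref{rellich.glob}, every regular solution satisfies
\begin{equation}\label{natural}
\|N(Du)\|_p^p\le c\min\big\{\|D_Tf\|_p^p,\ \|g\|_{p'}^{p'}\big\}.
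\end{equation}
By Lemma~\ref{fatou}, $Du$ then has a nontangential limit a.e., still denoted by $Du$, whose tangential part is $D_Tf$. By \eqref{gauss}, $A(Du)\cdot\nu=g$.

\section{Comparison estimates below the natural exponent}\label{sec.below}

\subsection{A Kato type inequality}
The next lemma controls the difference of two fluxes on the set where the traces agree. It is a form of the $L^1$ accretivity of the Dirichlet-to-Neumann map, for which see \cite{Ha}.

\begin{lemma}\label{kato}
Let $u_1,u_2$ be regular solutions with traces $f_1,f_2$ and fluxes $g_1,g_2$, and let $\Sigma=\{f_1\ne f_2\}$. Then
\[ \int_{\pO\setminus\Sigma}|g_1-g_2|\ds\le\int_\Sigma(g_1-g_2)\sgn(f_1-f_2)\ds. \]
\end{lemma}

\begin{proof}
Put $w=u_1-u_2$, $X=A(Du_1)-A(Du_2)$ and $w_\varepsilon=T_\varepsilon(w)/\varepsilon$, so that $X\cdot Dw_\varepsilon\ge0$. Let $\varphi$ be Lipschitz with $|\varphi|\le1$. The function $\psi=w_\varepsilon-(1-|w_\varepsilon|)\varphi$ has gradient $(1+\varphi\sgn w)Dw_\varepsilon-(1-|w_\varepsilon|)D\varphi$. Hence
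\[ \int_{\pO}(g_1-g_2)\psi\ds\ge-\int_\Omega(1-|w_\varepsilon|)X\cdot D\varphi\dy. \]
As $\varepsilon\to0$ the right-hand side tends to zero, because $X=0$ a.e. on $\{w=0\}$. We obtain $\int_{\pO\setminus\Sigma}(g_1-g_2)\varphi\ds\le\int_\Sigma(g_1-g_2)\sgn(f_1-f_2)\ds$, and take the supremum over $\varphi$.
\end{proof}

Both problems lead to a level set estimate in terms of
\[ J(H,\lambda)\coloneqq\int_{\pO}\min\Big\{\Big(\frac H\lambda\Big)^p,\Big(\frac H\lambda\Big)^{p-1}\Big\}\ds. \]
Multiplying $\lambda$ by a constant changes $J$ by a bounded factor. By Fubini's theorem,
\begin{equation}\label{J.int}
\int_0^\infty\lambda^{q-1}J(H,\lambda)\,d\lambda\le c\|H\|_q^q\qquad\text{for }p-1<q<p.
\end{equation}

\subsection{Comparison with a penalized problem}
The comparison function in the following proof is modeled on that of \cite[Section~1.3]{DKM}. In the interior setting the two right-hand sides coincide on the contact set. This is not true of boundary fluxes, and Lemma~\ref{kato} takes the place of that identity.

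\begin{lemma}\label{level.N}
Let $u$ be a regular solution and $H=|g|^{1/(p-1)}$. Then $\sigma(\{N(Du)>\lambda\})\le cJ(H,\lambda)$ for all $\lambda>0$.
\end{lemma}

\begin{proof}
Put $t=\lambda^{p-1}$ and $J=J(H,\lambda)$. Let $v$ minimize the convex and coercive functional
\[ \frac1p\int_\Omega|Dv|^p\dy+t\int_{\pO}|v-f|\ds \]
on $W^{1,p}(\Omega)$, and let $\tilde f$ be its trace. Minimality gives $|\int_\Omega A(Dv)\cdot D\varphi\dy|\le t\|\varphi\|_1$ for all $\varphi\in W^{1,p}(\Omega)$. Thus $v$ is $p$-harmonic and has a flux $\tilde g$ with $|\tilde g|\le t$. It is regular by Lemma~\ref{rellich}. Differentiating the functional along $v+s(u-v)$ at $s=0$ gives
\[ \int_{\pO}\tilde g(f-\tilde f)\ds=t\int_{\pO}|f-\tilde f|\ds. \]
Hence $\tilde g=t\sgn(f-\tilde f)$ a.e. on $\Sigma=\{f\ne\tilde f\}$. By Lemma~\ref{kato},
\[ \int_{\pO\setminus\Sigma}|g-\tilde g|\ds+t\sigma(\Sigma)\le\int_\Sigma|g|\ds\le\frac t2\sigma(\Sigma)+\int_{\{|g|>t/2\}}|g|\ds, \]
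and therefore
\begin{equation}\label{contact}
\sigma(\Sigma)+\frac1t\int_{\pO\setminus\Sigma}|g-\tilde g|\ds\le cJ.
\end{equation}
Outside $\Sigma$ we use $|\tilde g|\le\min\{|g|,t\}+\min\{|g-\tilde g|,t\}$, and on $\Sigma$ we use $|\tilde g|=t$. With \eqref{rellich.glob} and \eqref{contact}, this gives
\[ \lambda^{-p}\|D_T\tilde f\|_p^p\le ct^{-p'}\|\tilde g\|_{p'}^{p'}\le cJ. \]
By \eqref{maximal}, each of the sets $\{M(\mathbf 1_\Sigma)>\delta_1\}$, $\{M(D_T\tilde f)>\lambda\}$ and $\{Mg>t\}$ has measure at most $cJ$. Outside their union, Lemma~\ref{pointwise} and \eqref{N.E} give $N(Du)\le c\lambda$.
\end{proof}

\subsection{Comparison with truncated data}

\begin{lemma}\label{level.R}
Let $u$ be a regular solution and $H=M(D_Tf)$. Then $\sigma(\{N(Du)>\lambda\})\le cJ(H,\lambda)$ for all $\lambda>0$.
\end{lemma}

\begin{proof}
For $j\ge0$, put
\[ \lambda_j=2^j\lambda,\qquad O_j=\{H>\lambda_j\},\qquad I_j=\int_{\pO}\min\{H,\lambda_j\}^p\ds. \]
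Outside a null set we have $|f(x)-f(z)|\le c|x-z|(H(x)+H(z))$. So there is a $c\lambda_j$-Lipschitz function $f_j$ that equals $f$ a.e. outside $O_j$. Let $u_j$ be the regular solution with trace $f_j$, and let $g_j$ be its flux. Since $|D_Tf|\le H$ a.e., \eqref{rellich.glob} gives
\begin{equation}\label{gj}
\|g_j\|_{p'}^{p'}\le c\|D_Tf_j\|_p^p\le cI_j.
\end{equation}
As $H\in L^p(\pO)$, we have $f_j\to f$ in $W^{1,p}(\pO)$. Hence $u_j\to u$ in $W^{1,p}(\Omega)$ and $g_j\rightharpoonup g$ in $L^{p'}(\pO)$.

The functions $f_j$ and $f_{j+1}$ agree a.e. outside $O_j$. Also, $\sigma(O_j)\le\lambda_j^{-p}I_j$ and $I_{j+1}\le2^pI_j$. By Lemma~\ref{kato}, H\"older's inequality and \eqref{gj},
\[ \|g_{j+1}-g_j\|_1\le2\int_{O_j}|g_{j+1}-g_j|\ds\le c\,\sigma(O_j)^{1/p}I_j^{1/p'}\le c\lambda_j^{-1}I_j. \]
The sum $\sum_{j\ge0}\lambda_j^{-1}\min\{H,\lambda_j\}^p$ is at most $cH^p/\lambda$ where $H\le\lambda$, and at most $cH^{p-1}$ where $H>\lambda$. Summing in $j$, we conclude that $\|g-g_0\|_1\le c\lambda^{p-1}J(H,\lambda)$. Consequently,
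\[ \sigma(\{Mg>\lambda^{p-1}\})\le c\lambda^{1-p}\|g-g_0\|_1+c\lambda^{-p}\|g_0\|_{p'}^{p'}\le cJ(H,\lambda). \]
Since $\sigma(\{H>\lambda\})\le J(H,\lambda)$, the lemma follows from \eqref{est.pt}.
\end{proof}

When $p>n$, the comparison principle reaches exponents below $p-1$.

\begin{lemma}\label{level.large}
If $p>n$ and $n-1<q<p$, then every regular solution satisfies \eqref{est.R}.
\end{lemma}

\begin{proof}
Fix $s\in(n-1,q)$ and put $H=[M(|D_Tf|^s)]^{1/s}$. Morrey's inequality on $\pO$ gives $|f(z)-f(x)|\le c_2|z-x|H(x)$ for all $x,z\in\pO$. It suffices to prove that
\begin{equation}\label{level3}
\sigma(\{N(Du)>c\lambda\})\le c\lambda^{-p}I,\qquad I\coloneqq\int_{\pO}\min\{H,\lambda\}^p\ds,
\end{equation}
since integration in $\lambda$ then gives $\|N(Du)\|_q\le c\|H\|_q\le c\|D_Tf\|_q$. We may assume that $K=\{H\le\lambda\}$ is nonempty. The functions
\[ f^+(z)=\inf_{x\in K}\big(f(x)+c_2\lambda|z-x|\big),\qquad f^-(z)=\sup_{x\in K}\big(f(x)-c_2\lambda|z-x|\big) \]
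are $c_2\lambda$-Lipschitz and satisfy $f^-\le f\le f^+$, with equality on $K$. The corresponding regular solutions $u^\pm$ are continuous on $\overline\Omega$, and $u^-\le u\le u^+$. Their fluxes satisfy $\|g^\pm\|_{p'}^{p'}\le cI$.

Let $x\in K$ be such that $Mg^\pm(x)\le\lambda^{p-1}$. This excludes a set of measure at most $c\lambda^{-p}I$. By Lemma~\ref{pointwise}, $E^*(u^\pm;x)\le c\lambda$. The minimizing constants $b_r^\pm$ in $E(u^\pm;x,r)$ therefore satisfy $|b_r^\pm-b_{r/2}^\pm|\le c\lambda r$, and they tend to $f(x)$ as $r\to0$. It follows that
\[ \fint_{D_r}|u-f(x)|^\kappa\dy\le\sum_\pm\fint_{D_r}|u^\pm-f(x)|^\kappa\dy\le c(\lambda r)^\kappa\qquad\text{for }r\le R_0. \]
Moreover, $|u-f(x)|\le c\lambda$ in $\Omega$ by the maximum principle. Thus $E^*(u;x)\le c\lambda$, and \eqref{level3} follows from \eqref{N.E}.
\end{proof}

\section{Estimates above the natural exponent}\label{sec.above}

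In this section $u$ is a nonconstant regular solution, $G$ is the nontangential limit of $|Du|$, and $H$ is either $|g|^{1/(p-1)}$ or $|D_Tf|$. Note that $G$ is comparable to $|D_Tf|+|g|^{1/(p-1)}$. Fix $s$ with $\max\{1,p-1,p/\chi\}<s<p$. By \eqref{est.pt},
\begin{equation}\label{N.G}
N(Du)\le c\,[M(G^s)]^{1/s}.
\end{equation}
For $q>p$, estimates \eqref{est.N} and \eqref{est.R} therefore follow from
\begin{equation}\label{G.H}
\|G\|_q\le c\|H\|_q.
\end{equation}
Lemma~\ref{embed} with exponent $p/\chi$, together with \eqref{N.G} and the second inequality in \eqref{maximal}, gives
\begin{equation}\label{solid}
r^{-n}\int_{\Omega\cap B_r(x)}|Du|^p\dy\le c\,[M(G^s)(x)]^{p/s}\qquad\text{for }x\in\pO,\ r>0.
\end{equation}

Let $O_\lambda=\{M(G^p)>\lambda^p\}$. This set is open and contains $\{G>\lambda\}$ up to a null set. Given $\rho>0$, put $\lambda_0=c(\rho)\|G\|_p$ with $c(\rho)$ large. For $\lambda\ge\lambda_0$, the measure of $O_\lambda$ is so small that Whitney's lemma covers it by surface balls $S_i\subset O_\lambda$ of radii $r_i\le\rho$. These have bounded overlap, and a fixed dilate of each of them meets $\pO\setminus O_\lambda$. By this property and \eqref{solid}, in the chart at the center of $S_i$ we have
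\begin{equation}\label{whitney}
\fint_{S_i}G^p\ds+\fint_{D_{4r_i}}|Du|^p\dy\le(c_3\lambda)^p,
\end{equation}
where $c_3\ge1$ does not depend on $\rho\le R_0$.

\subsection{Lipschitz domains}
Here we follow Gehring's argument \cite{Ge}.

\begin{lemma}\label{gehring}
There is $q_\Omega>p$ such that \eqref{G.H} holds for $p<q<q_\Omega$.
\end{lemma}

\begin{proof}
We use \eqref{rellich.loc} and \eqref{solid} on small surface balls, and \eqref{rellich.glob} on large ones. This gives
\[ M(G^p)\le c\,M(H^p)+c\,[M(G^s)]^{p/s}\qquad\text{on }\pO. \]
Take $\rho=R_0$. For $\lambda\ge\lambda_0$, \eqref{whitney} and \eqref{maximal} yield
\[ \int_{\{G>\lambda\}}G^p\ds\le c\lambda^p\sigma(O_\lambda)\le c\lambda^{p-s}\int_{\{G>\lambda/c\}}G^s\ds+c\int_{\{H>\lambda/c\}}H^p\ds. \]
Let $\varepsilon=q-p\le1$. Multiply by $\varepsilon\lambda^{\varepsilon-1}$ and integrate over $(\lambda_0,k)$. With $c$ independent of $\varepsilon$ and $k$, we get
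\[ \int_{\pO}G^p\min\{G,k\}^\varepsilon\ds\le\lambda_0^\varepsilon\|G\|_p^p+c\varepsilon\int_{\pO}G^p\min\{G,k\}^\varepsilon\ds+c\|H\|_q^q. \]
For small $\varepsilon$ the middle term is absorbed. Let $k\to\infty$, and recall that $\|G\|_p\le c\|H\|_p$.
\end{proof}

\subsection{Domains that are $C^1$ or convex}
We need the following known bound. Suppose that $h$ is convex, and that $v\in W^{1,p}(D_2)$ is $p$-harmonic with zero flux or constant trace on $\Delta_2$. Then
\begin{equation}\label{convex}
\sup_{D_{3/2}}|Dv|\le c(n,p,m)\|Dv\|_{L^p(D_2)}.
\end{equation}
For zero flux this is the theorem of Banerjee and Lewis \cite{BL}. For a constant trace it follows from the exterior ball barrier and \eqref{interior}. If $h$ is linear, reflection suffices in both cases.

The next lemma uses the Rellich identity to turn weak convergence into strong convergence, in the spirit of \cite{JK82}.

\begin{lemma}\label{flat}
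Let $\Omega$ be $C^1$ or convex. There is $c_4\equiv c_4(n,p,m)\ge1$ such that, for every $\varepsilon>0$, there is $\rho\equiv\rho(n,p,\Omega,\varepsilon)\in(0,R_0]$ with the following property. If, in some chart,
\[ r\le\rho,\qquad\fint_{D_{4r}}|Du|^p\dy\le\lambda^p,\qquad\fint_{\Delta_{4r}}H^p\ds\le\rho\lambda^p, \]
then $\int_{\Delta_r\cap\{G>c_4\lambda\}}G^p\ds\le\varepsilon\lambda^pr^{n-1}$.
\end{lemma}

\begin{proof}
Take counterexamples with $\rho=1/k$, rescale them to $r=\lambda=1$, and subtract their mean values. Along a subsequence, $h_k\to h$ uniformly and $Dh_k\to Dh$ a.e., where $h$ is linear if $\Omega$ is $C^1$ and convex if $\Omega$ is convex. Moreover, $u_k\to v$ in $C^1_\loc(D_4)$. By the layer estimate in \eqref{rellich.loc}, $Du_k\to Dv$ in $L^p(D_2)$ after flattening.

Let $\xi_k$ be the nontangential limit of $Du_k$. By \eqref{rellich.loc}, $\xi_k$ is bounded in $L^p(\{|y'|<2\})$. Hence $D_Tf_k$ and $g_k$ converge weakly, in $L^p$ and $L^{p'}$ respectively, to the tangential gradient and the flux of $v$. One of these two limits is zero. So \eqref{convex} gives $|Dv|\le c_4/2$ in $D_{3/2}$, which defines $c_4$. Let $\xi$ be the nontangential limit of $Dv$ on $\Delta_{3/2}$.

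Put $Y(z)=z_nA(z)-\frac1p|z|^pe_n$. Inner variations of the $p$-energy show that $Y(Du_k)$ and $Y(Dv)$ are divergence free. Take $0\le\eta\in C_c^\infty(Z_{3/2})$ with $\eta=1$ on $\Delta_1$. By \eqref{natural}, \eqref{gauss} and the strong convergence of the gradients,
\begin{equation}\label{noether}
\int\eta\,Y(\xi_k)\cdot\nu_k\,d\sigma_k=\int Y(Du_k)\cdot D\eta\dy\longrightarrow\int Y(Dv)\cdot D\eta\dy=\int\eta\,Y(\xi)\cdot\nu\ds.
\end{equation}
We have $Y(z)\cdot\nu=-\frac1p|z|^p\nu_n$ if $z\perp\nu$, and $Y(z)\cdot\nu=\frac1{p'}|z|^p\nu_n$ if $z\parallel\nu$. Also, $\nu_n\ds=-dy'$. The maps $A\colon L^p\to L^{p'}$, $A^{-1}\colon L^{p'}\to L^p$ and $Y\colon L^p\to L^1$ are uniformly continuous on bounded sets.

If $H=|g|^{1/(p-1)}$, then the normal part of $A(\xi_k)$ tends to zero in $L^{p'}$, so $\xi_k-D_Tf_k\to0$ in $L^p$. If $H=|D_Tf|$, then the tangential part of $\xi_k$ tends to zero in $L^p$, so $|\xi_k|^{p-1}-|g_k|\to0$ in $L^{p'}$. In either case \eqref{noether} becomes
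\[ \int\eta\,|\xi_k|^p\,dy'\longrightarrow\int\eta\,|\xi|^p\,dy'. \]
Thus the weakly convergent sequence $D_Tf_k$ in the first case, or $g_k$ in the second, has convergent norms with respect to $\eta\,dy'$. By uniform convexity it converges strongly. Therefore $|\xi_k|\to|\xi|$ in $L^p(\{|y'|<1\})$. Since $|\xi|\le c_4/2$, this contradicts the choice of $u_k$.
\end{proof}

We conclude with a level set argument as in \cite{CP}.

\begin{lemma}\label{all.q}
If $\Omega$ is $C^1$ or convex, then \eqref{G.H} holds for every $q\in(p,\infty)$.
\end{lemma}

\begin{proof}
Given $\varepsilon>0$, take $\rho$ from Lemma~\ref{flat}, and let $\lambda\ge\lambda_0$. If $\fint_{\Delta_{4r_i}}H^p\ds\le\rho\lambda^p$, then by \eqref{whitney} that lemma applies to $S_i\subset\Delta_{r_i}$ at the level $c_3\lambda$. Otherwise $S_i\subset\{M(H^p)>\rho\lambda^p/c\}$, and we use \eqref{whitney} alone. Summing over $i$ and applying \eqref{maximal}, we obtain
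\[ \int_{\{G>c_3c_4\lambda\}}G^p\ds\le c\varepsilon\int_{\{G>\lambda/2\}}G^p\ds+c_\varepsilon\int_{\{H>\lambda/c_\varepsilon\}}H^p\ds, \]
where $c$ does not depend on $\varepsilon$. Multiplying by $\lambda^{q-p-1}$ and integrating over $(\lambda_0,k)$ gives
\[ \int_{\pO}G^p\min\{G,k\}^{q-p}\ds\le c\varepsilon\int_{\pO}G^p\min\{G,k\}^{q-p}\ds+c_\varepsilon\|H\|_q^q. \]
We choose $\varepsilon$ so small that $c\varepsilon\le1/2$, and let $k\to\infty$.
\end{proof}

\section{Proof of Theorems~\ref{thm.N}, \ref{thm.R} and \ref{thm.C1}}\label{sec.proof}

\subsection{Existence and uniqueness}
Let $q_\Omega=\infty$ if $\Omega$ is $C^1$ or convex. Otherwise take $q_\Omega$ from Lemma~\ref{gehring}.

\emph{Step 1: Regular solutions.} For these, \eqref{est.N} and \eqref{est.R} hold in the stated ranges. For $q=p$ this is \eqref{natural}, and for $q>p$ it follows from Lemmas~\ref{gehring} and \ref{all.q}. For $p-1<q<p$ we combine Lemmas~\ref{level.N} and \ref{level.R} with \eqref{J.int}; in the case of \eqref{est.R} we also use that $M$ is bounded on $L^q$, as $q>1$. The remaining exponents in Theorem~\ref{thm.R} occur only for $p>n$ and are covered by Lemma~\ref{level.large}. Finally, Lemma~\ref{level.N} gives \eqref{est.weak} for $\mu=g\,\sigma$.

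\emph{Step 2: Existence for $(\mathrm N)$.} Choose bounded functions $g_k$ of mean zero that converge to $g$ in $L^{q/(p-1)}(\pO)$. For a measure datum, choose them so that $g_k\sigma\overset{*}{\rightharpoonup}\mu$ and $\|g_k\|_1\le c|\mu|(\pO)$. Let $u_k$ be the variational solution with flux $g_k$ that vanishes at a fixed interior point. It is regular by Lemma~\ref{rellich}.

By Step~1, $N(Du_k)$ is bounded in $L^s(\pO)$ for every $s<p-1$. By Lemma~\ref{embed} and \eqref{interior}, a subsequence converges in $C^1_\loc(\Omega)$ to a $p$-harmonic function $u$, and $A(Du_k)$ is bounded in $L^{\ell}(\Omega)$ for some $\ell>1$. Hence \eqref{flux} passes to the limit for Lipschitz $\varphi$. Since $N(Du)\le\liminf_kN(Du_k)$, Fatou's lemma gives \eqref{est.N} and \eqref{est.weak}, respectively. In the first case, Lemma~\ref{fatou} and \eqref{gauss} show that $A(Du)\cdot\nu=g$ a.e.

\emph{Step 3: Existence for $(\mathrm R)$.} Choose Lipschitz functions $f_k\to f$ in $W^{1,q}(\pO)$, and let $u_k$ be the regular solutions with these traces. Integrating along vertical segments in a chart, we get
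\[ \|u_k(\cdot+te_n)-f_k\|_{L^q(\Delta_{R_0})}\le t\|N(Du_k)\|_q\le ct\|D_Tf_k\|_q\qquad\text{for }0<t<R_0. \]
Together with Lemma~\ref{embed}, this shows that the $u_k$ are locally bounded. A subsequence converges in $C^1_\loc(\Omega)$ to a $p$-harmonic function $u$, which satisfies \eqref{est.R} and $\|u(\cdot+te_n)-f\|_{L^q(\Delta_{R_0})}\le ct\|D_Tf\|_q$. Its nontangential limit, which exists by Lemma~\ref{fatou}, is therefore $f$.

\emph{Step 4: Uniqueness.} Let $u$ and $v$ solve the same problem, with $N(Du),N(Dv)\in L^q(\pO)$. Suppose first that $q\ge p-1$, and put $X=A(Du)-A(Dv)$ and $w=T_k(u-v)$. In a chart, $(wX)(x+te_n)\cdot\nu(x)\to0$ for a.e. $x$ as $t\to0$, and this quantity is dominated by $kN(X)\in L^1(\pO)$. Let $\eta\ge0$ be a Lipschitz function supported in the chart. We integrate by parts in $\{y_n>h(y')+t\}$ and let $t\to0$. Since $X\cdot Dw\ge0$, this gives
\[ \int_\Omega\eta\,X\cdot Dw\dy+\int_\Omega w\,X\cdot D\eta\dy=0. \]
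The same identity holds if $\eta$ is supported in $\Omega$. Summing over a partition of unity, we get $\int_\Omega X\cdot Dw\dy=0$ for all $k$. Hence $u-v$ is constant, and for $(\mathrm R)$ the constant is zero.

If $q<p-1$, then we are dealing with $(\mathrm R)$ and $q>n-1$. By Lemma~\ref{embed}, $Du$ and $Dv$ belong to $L^{\chi q}(\Omega)$, and $\chi q>n$. So $u$ and $v$ are continuous on $\overline\Omega$, and they coincide by the comparison principle. \qed

\subsection{Optimality of the exponents}\label{sec.sharp}
We verify the assertions of Remark~\ref{rmk.sharp}.

(i) In a planar sector of opening $\omega<2\pi$ there is a positive $p$-harmonic function $w_p=r^{\beta}\phi(\vartheta)$ that vanishes on the sides, with $\phi$ of class $C^1$ up to the endpoints. Its degree $\beta=\beta(p,\omega)$ tends to $1-1/p$ as $\omega\to2\pi$; see \cite{Kr,Ar}. Let $W$ be the part of the sector in the unit disc, and let $\Omega=W\times(-1,1)^{n-2}$.

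For $(\mathrm R)$, take a Lipschitz function $f\ge w_p$ on $\pO$ that vanishes near the origin. The regular solution satisfies $u\ge w_p$, so $N(Du)\ge r^{\beta(p,\omega)-1}/c$ near the origin. For $(\mathrm N)$, let $u(y_1,y_2)$ be conjugate to $w_{p'}$, which means that $A(Du)$ is the rotation of $Dw_{p'}$ by a right angle. Its flux is bounded, and $N(Du)\ge r^{(\beta(p',\omega)-1)/(p-1)}/c$. In both cases the exponent tends to $-1/p$ as $\omega\to2\pi$. So, for given $q>p$, we have $N(Du)\notin L^q(\pO)$ when $\omega$ is close to $2\pi$. By Step~4, no other solution has $N(Du)\in L^q(\pO)$.

(ii) If \eqref{est.N} held for $q=p-1$, Step~2 would give $N(A(Du))\in L^1(\pO)$ for every measure datum. By \eqref{gauss}, every such measure would be absolutely continuous, which is false.

(iii) Put $\beta_0=\frac{n-p}{p-1}$. Since $q<p-1$, we can choose $\beta$ with $\beta_0<\beta<\frac{n-1}q-1$. Let $P_r=\{|y|=r,\ y_n\ge0\}$. Let $w$ be $p$-harmonic in $B_1\setminus\overline{B_\rho}$, equal to $0$ on $\partial B_1$ and to $(y_n/\rho)_+$ on $\partial B_\rho$. Boundary continuity and Harnack's inequality give $w\ge1/c$ on $\partial B_{2\rho}$. Comparison with the radial solution then gives $w\ge\rho^{\beta_0}/c$ on $P_{1/2}$, with $c$ independent of $\rho\le1/8$. Fix $\rho$ so small that $w\ge2(2\rho)^\beta$ on $P_{1/2}$.

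Now remove the cone $C_\varepsilon=\{|y'|\le-\varepsilon y_n\}$ from the annulus, and impose zero values on it. Segments have zero $p$-capacity for $p\le n-1$, so the new solutions converge to $w$ as $\varepsilon\to0$. Fix $\varepsilon$ for which the new solution is at least $(2\rho)^\beta$ on $P_{1/2}$, and let $\Omega=B_1\setminus C_\varepsilon$. By scaling and comparison, every nonnegative $p$-harmonic function $u\in C(\overline\Omega)$ satisfies
\[ \min_{P_r}u\ge(2\rho)^\beta\min_{P_{2\rho r}}u\qquad\text{for }r\le1/2. \]
Let $r_k=(2\rho)^k/2$, and let $u_k$ be the solution with trace $f_k=(1-|y|/r_k)_+$. Boundary H\"older continuity and Harnack's inequality give $u_k\ge1/c$ on $P_{r_k}$. Hence $u_k(e_n/2)\ge r_k^\beta/c$. On the other hand, $f_k$ vanishes near $e_n$, so \eqref{est.R} would imply
\[ u_k(e_n/2)\le c\|N(Du_k)\|_q\le c\,r_k^{\frac{n-1}q-1}. \]
These two bounds are incompatible as $k\to\infty$.

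\end{document}
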